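\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\CZ}{\operatorname{CZ}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Symplectic cobordisms and the multiplicity of rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A deformation of a surface singularity gives Liouville cobordisms between contact links. We prove that for rational singularities, the semicontinuity of multiplicity depends only on the existence of such a cobordism: if the link of $X'$ is Liouville cobordant to the link of a rational singularity $X$, then $X'$ is rational, and its multiplicity and Milnor genus are at most those of $X$. We also show that strong symplectic cobordisms to the link of $X$ are governed by birational domination of finitely many topological types, extending the symplectic characterization of sandwiched singularities. No planarity assumption is needed. The proofs use embedded contact homology to construct a pseudoholomorphic hyperplane section through every point of every strong filling of the link of a rational singularity.
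\end{abstract}

\maketitle

\section{Introduction}

The link $Y$ of a normal surface singularity $(X,o)$ carries a canonical contact structure $\xi_{can}$, which depends only on the resolution graph \cite{CNP}. A smoothing of $X$ gives a Stein filling of the link. More generally, if a singularity $X'$ appears in a small deformation of $X$, there is a Liouville cobordism from the link of $X'$ to the link of $X$. (Our cobordisms are connected and go from the concave end to the convex end.) The symplectic category is larger than the algebraic one: even links of rational singularities have Stein fillings that are not Milnor fibers \cite{PS1,BPS}. One would like to know which laws of deformation theory survive in this larger category.

For rational singularities, the known answers rely on holomorphic curves of genus zero. These give the classification of fillings for quotient singularities \cite{Lis,BO} and restrictions on cobordisms between lens spaces \cite{ER}. Wendl's theorem \cite{We} applies to links with planar open books, which are the links of rational singularities with reduced fundamental cycle \cite{GGP}. Its extension by Min--Roy--Wang \cite{MRW} covers sandwiched singularities \cite{PS2}. Beke and Plamenevskaya \cite{BP} recently found the limit of this approach by classifying the singularities whose links admit planar multilink open books. These are all rational, but their intersection lattices must embed in a diagonal lattice, which excludes, for instance, every graph containing $E_6$.

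In this paper, we work with curves of higher genus and obtain results for \emph{all} rational singularities. Write $m(X)$ for the multiplicity of a rational singularity, and $g(X)$ for the genus of the Milnor fiber of a generic linear function on $X$. The latter is the \emph{Milnor genus}, the smallest genus of a Milnor open book on the link \cite{AB}. It vanishes exactly when the fundamental cycle of the minimal resolution is reduced.

\begin{theorem}\label{thm:main}
Let $X$ be a rational surface singularity and $X'$ any normal surface singularity. If there is a Liouville cobordism from the link of $X'$ to the link of $X$, then $X'$ is rational, and
$$
m(X')\leq m(X), \qquad g(X')\leq g(X).
$$
\end{theorem}

The main content is the two inequalities. For Stein cobordisms between rational homology spheres, rationality of $X'$ already follows from \cite{BoP}, and the case $g(X)=0$ of the second inequality is essentially the planarity obstruction of \cite{GGP}. The assumption on $X$ cannot be dropped, see Example~\ref{ex:nonrational}. Combined with a theorem of Artin, Theorem~\ref{thm:main} describes the multiplicity in contact-topological terms. Let $L(k,1)$ denote the contact link of the cone over the rational normal curve of degree $k$.

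\begin{cor}\label{cor:mult}
The multiplicity of a rational surface singularity is the largest $k$ for which there is a Liouville cobordism from $L(k,1)$ to its link.
\end{cor}

The theorem also applies to complex surfaces that are not assumed to be deformations of $X$.

\begin{cor}\label{cor:stein}
Let $V$ be a compact Stein domain in a normal complex surface. Suppose that $\partial V$ is smooth and contactomorphic to the link of a rational singularity of multiplicity $m$. Then all singular points of $V$ are rational of multiplicity at most $m$, and the interior of $V$ embeds properly in $\C^{\max(4,m+1)}$. For $m\geq 3$, this dimension cannot be lowered in general.
\end{cor}

A \emph{symplectic configuration} is a connected union of closed embedded symplectic surfaces that meet in transverse positive double points. We have a sharp restriction on the configurations in a minimal filling.

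\begin{theorem}\label{thm:minimal}
Let $W$ be a minimal strong filling of the link of a rational singularity $X$. The dual graph of any symplectic configuration in $W$ is the resolution graph of a rational singularity of multiplicity at most $m(X)$. In particular, every closed connected symplectic surface in $W$ is a sphere of self-intersection at least $-m(X)$.
\end{theorem}

Non-exact cobordisms behave differently, since they include birational modifications. We say that $X'$ \emph{dominates} a topological type $X_1$ if a good resolution graph of $X'$ is a subgraph of a good resolution graph of $X_1$. We count a smooth point as a rational singularity with $m=1$ and $g=0$. The singularities that dominate it are the sandwiched ones.

\begin{theorem}\label{thm:strong}
For every rational singularity $X$, there are finitely many topological types $X_1,\dots,X_k$ of rational singularities, with $m(X_i)\leq m(X)$ and $g(X_i)\leq g(X)$, that have the following property. The link of a normal surface singularity $X'$ admits a strong symplectic cobordism to the link of $X$ if and only if $X'$ dominates some $X_i$.

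Consequently, $X'$ dominates a rational singularity of multiplicity at most $m$ if and only if its link is strongly cobordant to the link of such a singularity.
\end{theorem}

For $m=1$, this says that $X'$ is sandwiched if and only if its link is strongly cobordant to the standard sphere, a cobordism version of \cite[Theorem 1.1]{BP}. As $m$ grows, we get an infinite hierarchy that exhausts the rational singularities (Example~\ref{ex:hierarchy}).

All these results come from one existence statement. A Milnor fiber of $X\subset \C^N$ is swept out by parallel hyperplane sections. We show that an arbitrary filling has a similar family of curves.

\begin{theorem}\label{thm:sweep}
The link $(Y,\xi_{can})$ of a rational singularity $X$ has a contact form and a nullhomologous set $\alpha$ of Reeb orbits with the following property. Let $\hW$ be the completion of any strong filling, with a generic compatible almost complex structure $J$, cylindrical at infinity. Then almost every point of $\hW$ lies on an odd number of embedded $J$-holomorphic curves of genus $g(X)$ that are asymptotic to $\alpha$ and homologous to a Seifert surface of $\alpha$ in $Y$.
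\end{theorem}

When $g(X)>0$ these curves may intersect one another. We therefore do not obtain a Lefschetz fibration or a classification of fillings, and we do not determine the list in Theorem~\ref{thm:strong} for a given $X$.

To prove Theorem~\ref{thm:sweep}, we express the index in embedded contact homology (ECH) through the Riemann--Roch function of the resolution. Related index calculations are known for concave toric domains \cite{CCFHR,Tr} and for circle bundles \cite{NW}. Artin's rationality criterion then says that the fundamental cycle gives the lowest nonempty generator, so the curves asymptotic to it cannot break at infinity. We control multiple covers by the idea behind Hutchings's tame cobordisms \cite{H3}. Finally, a curve through a point of a symplectic configuration has to contain the whole configuration, and the inequalities follow from positivity of intersections.

Section~\ref{sec:background} contains the background on singularities and a lemma on fillings. In Section~\ref{sec:reeb} we construct the contact form and compute the index. Theorem~\ref{thm:sweep} is proved in Section~\ref{sec:curves}, and the remaining results in Section~\ref{sec:cobordisms}.

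\section{Rational singularities and their fillings}\label{sec:background}

Let $\Gamma$ be the dual graph of a good resolution of $(X,o)$. Let $L(\Gamma)$ be the negative definite lattice spanned by the exceptional curves $E_v$, and let $K$ be the canonical class. Set
$$
E=\sum_v E_v,\qquad \chi(\ell)=-\tfrac12\,\ell\cdot(\ell+K).
$$
The \emph{Lipman cone} consists of the nonzero $\ell\in L(\Gamma)$ with $\ell\cdot E_v\leq 0$ for all $v$. Its elements have positive coefficients, and it has a unique smallest element, the fundamental cycle $Z$.

By Artin's criterion \cite{A1}, $X$ is rational if and only if $\chi(\ell)\geq 1$ for all $\ell>0$. We then call $\Gamma$ rational. In this case $\Gamma$ is a tree of spheres, the minimal resolution is good, $\chi(Z)=1$, and the embedding dimension is $m+1$. A generic hyperplane section has $r=-Z\cdot E$ branches and $\delta$-invariant $m-1$, and
\begin{equation}\label{eq:mg}
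m=-Z^2=K\cdot Z+2,\qquad g=m-r.
\end{equation}
These numbers do not depend on the resolution, because $Z$ pulls back under blowups.

\begin{lemma}\label{lem:lattice}
Let $\Gamma$ be rational.
\begin{enumerate}
\item The only element $\ell$ of the Lipman cone with $\chi(\ell)=1$ is $Z$.
\item Suppose that $\Gamma$ has no $(-1)$ vertices. Then $m(\Gamma')\leq m(\Gamma)$ for every connected subgraph $\Gamma'$, and $L(\Gamma)$ has no vectors of square $-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\ell=Z+D$ with $D>0$, then $\chi(\ell)=\chi(Z)+\chi(D)-Z\cdot D\geq 2$. This proves (1).

In (2) we have $K\cdot E_v\geq 0$ for all $v$. The restriction of $Z$ to $\Gamma'$ lies in the Lipman cone of $\Gamma'$. Thus the fundamental cycle of $\Gamma'$ is at most $Z$, and the first claim follows from \eqref{eq:mg}. Write a vector of square $-1$ as $A-B$, where $A,B\geq 0$ have no common components. Then $-1\leq A^2+B^2$, so we may assume that $B=0$. But then $\chi(A)=(1-K\cdot A)/2<1$, a contradiction.
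\end{proof}

After a small isotopy, the surfaces of a symplectic configuration meet $\omega$-orthogonally \cite[Lemma 2.3]{Go}. If its graph is negative definite, the configuration then has arbitrarily small convex neighborhoods \cite[Theorem 1.2]{GS}. The boundary of such a neighborhood is the corresponding link with its canonical contact structure \cite{PaS}. We call these neighborhoods \emph{symplectic plumbings}. They exist for every good resolution graph.

For a symplectic 4-manifold $(W,\omega)$, put $K=-c_1(TW)$ and define $\chi$ on $H_2(W)$ by the same formula as above. The next lemma shows that every filling of a rational link satisfies Artin's criterion. It combines standard results of Ozsv\'ath and Szab\'o.

\begin{lemma}\label{lem:filling}
Let $(W,\omega)$ be a strong filling of the link $Y$ of a rational singularity. Then $b_1(W)=0$, the intersection form of $W$ is negative definite, and $\chi(D)\geq 1$ for every $D\in H_2(W)$ with $\omega(D)>0$.
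\end{lemma}

\begin{proof}
The link is an L-space \cite{Ne}. By \cite[Theorem 1.4]{OS3}, every filling of $Y$ has $b_2^+=0$, and $Y$ has no connected semi-filling with disconnected boundary. A primitive class in $H^1(W;\Z)$ would restrict to zero on $Y$, and so define a connected double cover of $W$ with boundary $Y\sqcup Y$. Hence $b_1(W)=0$.

Attach a concave cap with $b_2^+\geq 2$ to get a closed symplectic manifold $M$, \cite{EH}. Let $\mathfrak s_0$ be its canonical Spin$^c$ structure, with $c_1(\mathfrak s_0)=-K$, and let $\mathfrak s=\mathfrak s_0-PD(D)$. The two structures agree on the cap, and
$$
c_1(\mathfrak s)^2-c_1(\mathfrak s_0)^2=-8\chi(D).
$$
Since $W$ is negative definite with $b_1=0$, both structures induce isomorphisms $HF^\infty(S^3)\to HF^\infty(Y,\mathfrak s_0|_Y)$, see the proof of \cite[Theorem 9.6]{OS1}. As $HF^-(Y,\mathfrak s_0|_Y)\cong\Z[U]$, the elements $F^-_{W,\mathfrak s}(1)$ and $F^-_{W,\mathfrak s_0}(1)$ are powers of $U$ up to sign.

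Suppose that $k=-\chi(D)\geq 0$. The grading formula gives $F^-_{W,\mathfrak s_0}(1)=\pm U^kF^-_{W,\mathfrak s}(1)$. Computing the mixed invariants of $M$ with an admissible cut in the cap, we find that $\Phi_{M,\mathfrak s}(U^k)=\pm\Phi_{M,\mathfrak s_0}(1)$. By \cite[Theorem 1.1]{OS2}, $\Phi_{M,\mathfrak s_0}(1)=\pm1$, and any $\mathfrak s$ with nonzero mixed invariant satisfies $c_1(\mathfrak s)\cdot[\omega]\geq c_1(\mathfrak s_0)\cdot[\omega]$. This means that $\omega(D)\leq 0$.
\end{proof}

\section{Reeb orbits and the Lipman cone}\label{sec:reeb}

From now on, $(Y,\xi)$ is the contact link of a fixed rational singularity with invariants $m,r,g$. We recall what we need about ECH, over $\Z/2$, from \cite[Sections 1 and 3]{H2}.

Fix a nondegenerate contact form $\lambda$. An \emph{orbit set} $\beta=\prod\gamma_i^{n_i}$ is a finite set of embedded Reeb orbits with positive multiplicities. We allow hyperbolic orbits to have multiplicity greater than one, and write $|\beta|=\sum n_i$. Since $H_2(Y)=0$, a nullhomologous $\beta$ bounds a unique relative class $S_\beta$. Its ECH index is
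$$
I(\beta)=c_\tau(S_\beta)+Q_\tau(S_\beta)+\sum_i\sum_{k=1}^{n_i}\CZ_\tau(\gamma_i^k).
$$
Here $\tau$ is a trivialization of $\xi$ over the orbits, $c_\tau$ is the relative Chern number, and $Q_\tau$ is the relative intersection form. Let $J_Y$ be a generic cylindrical almost complex structure on $\R\times Y$. We use two facts.
\begin{itemize}
\item[(a)] If there is a $J_Y$-holomorphic current with positive asymptotics $\beta$ and negative asymptotics $\beta'$, then the action of $\beta'$ is at most that of $\beta$, and $I(\beta')\leq I(\beta)$. The indices are equal only if the current is a union of trivial cylinders \cite[Proposition 3.7]{H2}.
\item[(b)] The map $U$ counts currents of index $2$ through a generic point. Let $c^{ECH}_1(\lambda)$ be the infimum of the numbers $L$ such that $[\emptyset]$ is in the image of $U$ on the part of ECH with action less than $L$. This number extends continuously to degenerate forms, and $c_1^{ECH}(h\lambda)\leq(\max h)\,c_1^{ECH}(\lambda)$ for positive functions $h$.
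\end{itemize}
In our case $[\emptyset]\neq 0$, because $\xi$ is Stein fillable \cite{BdO}. Moreover, ECH is isomorphic to $HF^+(-Y)$ as a module over $U$, \cite{Ta,KLT}. Since $Y$ is an L-space, $U$ is surjective, and so $c_1^{ECH}$ is finite.

\begin{prop}\label{prop:form}
There are a nondegenerate contact form $\lambda$ for $\xi$, a trivialization $\tau$, a number $L$, and a nullhomologous orbit set $\alpha=\prod e_v^{a_v}$ of action less than $L$, with $|\alpha|=r$, such that:
\begin{enumerate}
\item The orbits $e_v$ are elliptic, with $\CZ_\tau(e_v^k)=-1$ for $1\leq k\leq a_v$. The class $S=S_\alpha$ has $Q_\tau(S)=m$ and $c_\tau(S)=r-m+2$.
\item Every nonempty nullhomologous orbit set $\beta$ of action less than $L$ has $I(\beta)\geq 2$, with equality if and only if $\beta=\alpha$.
\item On the chain level, $U\alpha=\emptyset$.
\end{enumerate}
\end{prop}

\begin{proof}
After a blowup, we may assume that $\Gamma$ has an edge. We use the model of the symplectic plumbing $P$ from \cite[Section 3]{GS}. Let $F_v$ be the complement in $E_v$ of small disks around the double points. Over $F_v$, the plumbing is $F_v\times D^2$, and the Liouville form away from $E_v$ is
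$$
\sigma_v+(w_v+\rho)\,d\theta .
$$
Here $d\sigma_v$ is an area form on $F_v$, $w_v>0$, and $(\sqrt{2\rho},\theta)$ are polar coordinates on $D^2$. Near a double point $E_v\cap E_{v'}$, the plumbing is toric. Its moment image is a neighborhood of the corner of the quadrant $\{x\geq w_v,\ y\geq w_{v'}\}$, and the Liouville form is $x\,d\theta_1+y\,d\theta_2$. On the overlap, $F_v$ has a collar coordinate $t$ that increases towards the double point, and both $t$ and $\rho$ are affine functions of $(x,y)$. The boundary $Y$ is given by $\rho=\delta$ over each $F_v$, and by a convex curve in each quadrant. Let $\lambda_0$ be the induced contact form, and fix $L>2c_1^{ECH}(\lambda_0)$.

We first perturb the hypersurface. Choose a Morse function $f_v$ on $F_v$ with one minimum and no maxima, equal to $t+\mathrm{const}$ near each boundary circle. Over $F_v$, take the hypersurface $\rho=\delta+\epsilon f_v$. In each quadrant this gives two line segments, one nearly vertical and one nearly horizontal, whose outward normals have positive coordinates. Join them by an arc of nonzero curvature to get a smooth convex curve close to the original one. For small $\epsilon$, the new contact form is $h\lambda_0$ with $h<2$.

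Over $F_v$, the Reeb field is a positive multiple of $\partial_\theta+\epsilon V_v$, where $\iota_{V_v}d\sigma_v=df_v$. The periods of the nonconstant closed orbits of $V_v$ are bounded below. So for small $\epsilon$, the only orbits of action at most $L$ over $F_v$ are covers of the fibers over critical points. Let $\tau$ be the framing by nearby fibers. Saddles give positive hyperbolic orbits with $\CZ_\tau=0$. The minimum gives an elliptic orbit $e_v$ with a small negative rotation angle, so its covers of action at most $L$ have $\CZ_\tau=-1$.

Over each joining arc, the orbits of action at most $L$ form finitely many Morse--Bott tori. They lie over the points whose outward normal is a primitive vector $(p,q)$ with $p,q>0$ and $p+q$ bounded. Let $\tau$ be the framing given by these tori. The usual small perturbation replaces each torus by two of its orbits. The unperturbed linearized flow is a shear in the framing $\tau$, so the covers of these orbits of action at most $L$ have $\CZ_\tau\in\{-1,0,1\}$. A last small perturbation, away from the orbits found so far, makes the form nondegenerate without creating orbits of action less than $L$. This is $\lambda$. Note that
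\begin{equation}\label{eq:cz}
\CZ_\tau(\gamma)\geq -1\quad\text{for every orbit $\gamma$ of action less than $L$.}
\end{equation}

Next we compute the index. Perform toric blowups at the double points until each of the vectors $(p,q)$ above corresponds to an exceptional curve. We get a plumbing $P'$ with the same boundary and a rational graph $\Gamma'$. By convexity, the tori appear in the same order as the corresponding curves. Hence the embedded orbits $\gamma$ of action less than $L$ bound pairwise disjoint normal disks $D_\gamma\subset P'$, each meeting the exceptional divisor once, positively. The pushoff of $\gamma$ along $\tau$ bounds a parallel disk, so $Q_\tau$ vanishes on the span of these disks. Also $c_\tau(D_\gamma)=1$. Indeed, take the wedge product of the vector field that rotates $D_\gamma$ with the direction of this pushoff. This is a section of $\det_\C TP'$ that agrees with $\tau$ on the boundary and has a single positive zero.

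Let $\beta=\prod\gamma_i^{n_i}$ be nonempty and nullhomologous, of action less than $L$. In $P'$ we can write
$$
S_\beta=\sum n_iD_{\gamma_i}+\ell,\qquad \ell\in L(\Gamma').
$$
Since $S_\beta\cdot E_u=0$ for all $u\in\Gamma'$, the number $-\ell\cdot E_u$ is the total multiplicity of the orbits of $\beta$ over $E_u$. In particular, $\ell$ lies in the Lipman cone. We get $Q_\tau(S_\beta)=-\ell^2$ and $c_\tau(S_\beta)=|\beta|-K\cdot\ell$, and therefore
\begin{equation}\label{eq:index}
I(\beta)=2\chi(\ell)+\sum_i\sum_{k=1}^{n_i}\left(\CZ_\tau(\gamma_i^k)+1\right).
\end{equation}
Rationality and \eqref{eq:cz} give $I(\beta)\geq 2$. If equality holds, then $\ell$ is the fundamental cycle of $\Gamma'$ by Lemma~\ref{lem:lattice}. This is the pullback of $Z$, so it is orthogonal to the new exceptional curves, and all orbits of $\beta$ lie over the surfaces $F_v$. Saddles are excluded by \eqref{eq:index}. Thus $\beta$ equals
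$$
\alpha=\prod e_v^{a_v},\qquad a_v=-Z\cdot E_v .
$$

Finally, $c_1^{ECH}(\lambda)<L$ by (b). So there is a cycle of index $2$ and action less than $L$ that $U$ maps to the nonzero class $[\emptyset]$. This cycle can only be $\alpha$, which therefore has action less than $L$ and index $2$. The only generator of index $0$ and action less than $L$ is $\emptyset$, so $U\alpha=\emptyset$. The values in (1) follow from \eqref{eq:mg}.
\end{proof}

\section{Hyperplane sections in symplectic fillings}\label{sec:curves}

Let $W$ be a strong filling of $(Y,\xi)$. After rescaling and attaching a piece of the symplectization, we may assume that its boundary contact form is $\lambda$. This does not affect minimality. Let $\hW=W\cup[0,\infty)\times Y$, and let $J$ be a compatible almost complex structure that equals $J_Y$ on the end.

A \emph{simple curve} is a connected, somewhere injective $J$-holomorphic curve of finite energy. It is either closed or has positive punctures. We call $J$ \emph{regular} if all punctured simple curves are Fredholm regular; this is the meaning of ``generic'' in Theorem~\ref{thm:sweep}. No condition is placed on closed curves. A punctured simple curve either lies in the end, where it is regular by the choice of $J_Y$, or enters the interior of $W$ through a collar. Hence we can make $J$ regular without changing it on a given compact subset of the interior of $W$. We fix a regular $J$.

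We consider only curves and relative classes whose asymptotics are part of $\alpha$. For such a class $A$, let $N(A)$ be the total multiplicity of its asymptotics, and put
$$
A\cdot B=Q_\tau(A,B),\qquad \kappa(A)=N(A)-c_\tau(A).
$$
The pairing is bilinear and $\kappa$ is additive. On closed classes, they are the intersection form and the pairing with $K$. By Proposition~\ref{prop:form}(1), the ECH index takes the same form as for closed curves:
$$
I(A)=A^2-\kappa(A).
$$
We regard $S$ as a class in the end of $\hW$. Then $S^2=m$ and $I(S)=2$, and $S\cdot D=0$ for every closed class $D$.

\begin{lemma}\label{lem:positive}
Let $C$ be a punctured simple curve.
\begin{enumerate}
\item The Fredholm index $\ind C$ is even, $0\leq\ind C\leq I(C)$, and $C^2\geq N(C)-1\geq 0$.
\item If $C'\neq C$ is a simple curve, then $C\cdot C'\geq 0$. The inequality is strict if the curves intersect or have ends at covers of the same orbit.
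\end{enumerate}
\end{lemma}

\begin{proof}
Every end has Conley--Zehnder index $-1$, so the index formula becomes
\begin{equation}\label{eq:fredholm}
\ind C=2g(C)-2+2c_\tau(C).
\end{equation}
This is nonnegative by regularity. It is at most $I(C)=C^2+c_\tau(C)-N(C)$ by the index inequality \cite[Theorem 4.15]{H1}. Eliminating $c_\tau(C)$, we get
$$
C^2\geq \tfrac12\ind C+g(C)+N(C)-1 ,
$$
which proves (1).

By the definition of $Q_\tau$, the number $C\cdot C'$ is the count of intersection points minus the linking numbers of the ends at common orbits. Intersection points count positively. Suppose two ends of multiplicities $q,q'$ approach an orbit with rotation number $\vartheta$. Their linking number is at most $\max(q\lfloor q'\vartheta\rfloor,q'\lfloor q\vartheta\rfloor)$, see \cite[Section 5.1]{H2}. In our case both floors equal $-1$, so this linking number is negative.
\end{proof}

A \emph{current} is a finite sum of distinct simple curves with positive multiplicities. We write it as $\cC=\cC_0+D$, where $\cC_0=\sum d_iC_i$ is the punctured part and $D$ is the closed part. Join two distinct components by an edge when their pairing is positive, and call $\cC$ \emph{connected} if the resulting graph is connected. If $\cC$ is in the class $S$, we can compute $I(\cC_0)=I(S-D)$ in two ways:
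\begin{equation}\label{eq:key}
2-2\chi(D)=\sum_i d_iI(C_i)+\sum_i d_i(d_i-1)C_i^2+2\sum_{i<j}d_id_j\,C_i\cdot C_j .
\end{equation}
By Lemma~\ref{lem:positive}, every term on the right is nonnegative.

Let $\cM$ be the space of simple curves in the class $S$ with Fredholm index $2$. It is a 2-manifold. By \eqref{eq:fredholm}, a simple curve in the class $S$ has index $2$ exactly when its genus is $m-r=g$. These curves give equality in the index inequality, so they are embedded, and the multiplicities of their ends are determined by $\alpha$, \cite[Theorem 4.15]{H1}. In particular, they all have the same Euler characteristic.

Let $B\subset\hW$ be the union of the closed simple curves and the punctured simple curves of index $0$. There are countably many of each. For punctured curves this follows from regularity. For closed curves, negative definiteness allows at most one simple curve in each homology class.

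\begin{lemma}\label{lem:compact}
Let $C_n\in\cM$, and suppose that points $p_n\in C_n$ converge to $p\in\hW$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item The curves $C_n$ converge on compact sets to a connected current $\cC$ in the class $S$ that passes through $p$.
\item For every neighborhood $\mathcal N$ of $\alpha$ in $Y$ there is an $R$ such that, for large $n$, the part of $C_n$ in $[R,\infty)\times Y$ lies in $[R,\infty)\times \mathcal N$.
\item If $p\notin B$, then $\cC\in\cM$, and $C_n\to\cC$ in $\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
The genus and the homology class are fixed, so a subsequence converges to a connected holomorphic building \cite{BEHWZ}. Its bottom level lies in $\hW$ and passes through $p$. Let $\beta$ be the orbit set at the top of this level. It is nonempty because the building is connected, and it is homologous to $\alpha$ in $Y$. By fact (a), it has action less than $L$ and $I(\beta)\leq 2$. Proposition~\ref{prop:form}(2) gives $\beta=\alpha$. By (a) again, all nonconstant components of the upper levels cover trivial cylinders. This proves (2), and shows that the bottom level gives a current $\cC$ in the class $S$. Its components can be joined within the building only at intersection points or along common orbits. So $\cC$ is connected, by Lemma~\ref{lem:positive}(2) and positivity of intersections.

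If $p\notin B$, then $\cC$ has a punctured component of index at least $2$. By \eqref{eq:key}, $\chi(D)\leq 0$, so $D=0$ by Lemma~\ref{lem:filling}. Now \eqref{eq:key} shows that this component has index $2$ and multiplicity one, and pairs to zero with all other components. As $\cC$ is connected, there are no others, and $\cC\in\cM$. This curve already has the Euler characteristic of $C_n$. Any node, constant component or nontrivial upper level of the stable building would contribute negatively, so none occurs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sweep}]
Consider the evaluation map from the 4-manifold $\{(C,p): C\in\cM,\ p\in C\}$ to $\hW$. By Lemma~\ref{lem:compact}, the preimage of every compact subset of $\hW\setminus B$ is compact. Almost every point is a regular value outside $B$. Since $B$ is a countable union of surfaces, any two such points can be joined by a path that misses $B$ and is transverse to the evaluation map. The preimage of this path is a compact 1-manifold. Hence the number of curves through such a point is finite, and its parity does not depend on the point.

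We compute the parity at $(s,y)$, where $y\in Y$ is generic and $s$ is large and generic. We claim that every curve of $\cM$ through this point is disjoint from $W$. Otherwise, there would be curves $C_n$ that meet $W$ and pass through $(s_n,y)$ with $s_n\to\infty$. Since $y$ does not lie on $\alpha$, this contradicts Lemma~\ref{lem:compact}(2).

On the other hand, the coefficient of $\emptyset$ in $U\alpha$ counts the finitely many currents in $\R\times Y$ from $\alpha$ to $\emptyset$ through $(0,y)$. After translation by a large $s$, they lie in the end of $\hW$. Each of their components has positive index because it can be translated, so by \eqref{eq:key} each of these currents is a single curve of $\cM$. They are therefore exactly the curves of $\cM$ through $(s,y)$. Their number is odd by Proposition~\ref{prop:form}(3).
\end{proof}

Approximating an arbitrary point by generic ones and applying Lemma~\ref{lem:compact}(1), we obtain

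\begin{cor}\label{cor:everypoint}
For every regular $J$, each point of $\hW$ lies on a connected current in the class $S$. \qed
\end{cor}

\section{Cobordisms between singularity links}\label{sec:cobordisms}

We now take a hyperplane section through a point of a symplectic configuration. As in the algebraic setting, its compact part turns out to be a fundamental cycle.

\begin{prop}\label{prop:config}
Let $W$ be a strong filling of $(Y,\xi)$, and let $\Gamma'\subset W$ be a symplectic configuration with orthogonal intersections. Choose a regular $J$ for which $\Gamma'$ is holomorphic. Then $\Gamma'$ is contained in a configuration $\Delta$ of $J$-holomorphic spheres whose graph is rational, with
$$
m(\Delta)\leq m,\qquad g(\Delta)\leq g.
$$
Every closed simple curve that meets $\Delta$ is a component of $\Delta$.
\end{prop}

\begin{proof}
Let $\cC=\cC_0+D$ be a connected current in the class $S$ through a point of $\Gamma'$. Every closed simple curve $F$ has $\cC\cdot F=S\cdot F=0$. By positivity of intersections, if $F$ meets $\cC$, then it is a component of $D$. Let $\Delta$ be the support of $D$. Then $\Delta$ contains $\Gamma'$ and has the last property in the statement.

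By \eqref{eq:key}, $\chi(D)\leq 1$. By Lemma~\ref{lem:filling}, $\chi\geq 1$ on every positive cycle supported on $\Delta$. Since $\chi$ is additive on disjoint cycles, $\Delta$ is connected and $\chi(D)=1$. For a single component $F$, the inequality $\chi(F)\geq 1$ and the adjunction formula show that $F$ is an embedded sphere. If $F_1,\dots,F_n$ are all the components and $E_\Delta=\sum F_j$, then
$$
1\leq\chi(E_\Delta)=n-\sum_{i<j}F_i\cdot F_j .
$$
So $\Delta$ is a tree of spheres meeting in transverse double points.

The classes $F_j$ are linearly independent. Indeed, a relation can be written as $A=A'$, where $A,A'\geq 0$ have no common components. Then $A^2=A\cdot A'\geq 0$, so both classes are torsion in $H_2(W)$. They have zero area, and hence both cycles are zero. Thus $\Delta$ is a negative definite graph, and it is rational by Artin's criterion.

We have $D\cdot F_j=-\cC_0\cdot F_j\leq 0$ for all $j$. By Lemma~\ref{lem:lattice}(1), $D$ is the fundamental cycle of $\Delta$. Since $\cC_0^2=(S-D)^2=m+D^2$, we get
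$$
m(\Delta)=m-\cC_0^2,\qquad g(\Delta)=m(\Delta)+D\cdot E_\Delta=m-\cC_0\cdot(\cC_0+E_\Delta).
$$
Lemma~\ref{lem:positive} gives $\cC_0^2\geq 0$, and the first inequality follows. For the second, write $\cC_0=\sum d_iC_i$. The current $\cC$ is connected and $D\neq 0$, so each $C_i$ pairs positively with some other component. By Lemma~\ref{lem:positive},
$$
C_i\cdot(\cC_0+E_\Delta)\geq C_i^2+1\geq N(C_i).
$$
Summing with multiplicities, we get $\cC_0\cdot(\cC_0+E_\Delta)\geq|\alpha|=r$. Therefore $g(\Delta)\leq m-r=g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
Make the intersections orthogonal and apply Proposition~\ref{prop:config}. Since $W$ is minimal, $\Delta$ has no $(-1)$ vertices. The theorem follows from Lemma~\ref{lem:lattice}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We only use that the cobordism $W'$ is strong and that its symplectic form is exact. Attach the symplectic plumbing $P$ of a good resolution graph $\Gamma'$ of $X'$ to the concave end. This gives a strong filling $W=P\cup W'$ of $Y$. Let $\Delta\supset\Gamma'$ be as in Proposition~\ref{prop:config}. Then $\Gamma'$ is rational, and it suffices to show that $\Delta=\Gamma'$.

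Suppose that $F$ is a component of $\Delta$ that is not in $\Gamma'$. Since $\partial P$ is a rational homology sphere, $[F]=A+A'$ with $A\in H_2(P;\Q)$ and $A'\in H_2(W';\Q)$. For every $v\in\Gamma'$ we have $A\cdot E_v=F\cdot E_v\geq 0$, so all coefficients of $A$ are nonpositive. By exactness, $\omega(A')=0$. Thus $\omega(F)\leq 0$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:mult} and~\ref{cor:stein}]
Let $V$ be as in Corollary~\ref{cor:stein}, with the K\"ahler form of a strictly plurisubharmonic defining function. Near a singular point, subtracting a pluriharmonic function gives a potential with a nondegenerate minimum in a local embedding. Its small level sets are copies of the contact link. Remove the corresponding neighborhoods of all singular points, and fill in all but one of the links by Stein fillings \cite{BdO}. We get a strong cobordism from the remaining link to $\partial V$, so the remaining singular point is rational by Proposition~\ref{prop:config}.

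Thus all the links are rational homology spheres. By the Mayer--Vietoris sequence, the symplectic form on each of these cobordisms is exact, and its primitive can be chosen to agree with the contact forms at the ends. Theorem~\ref{thm:main} now bounds the multiplicities by $m$, and hence the local embedding dimensions by $m+1$. By Sch\"urmann's theorem \cite{Sch}, a Stein surface with isolated singularities of embedding dimension at most $e$ embeds properly in $\C^{\max(4,e)}$. A neighborhood of the given singularity has a point of embedding dimension $m+1$, which shows sharpness. This proves Corollary~\ref{cor:stein}.

By a theorem of Artin \cite{A2}, a rational singularity of multiplicity $m$ deforms to the cone over the rational normal curve of degree $m$. Applying the above construction to a nearby fiber, we get a Liouville cobordism from $L(m,1)$ to the link. Theorem~\ref{thm:main} excludes $L(k,1)$ for $k>m$.
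\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Consider all graphs $\Delta$ produced by Proposition~\ref{prop:config}, for all strong fillings of $Y$ and all configurations in them. Their topological types form our list, and they satisfy the required bounds on $m$ and $g$.

If the link of $X'$ is strongly cobordant to $Y$, we attach a plumbing as in the proof of Theorem~\ref{thm:main} and find that $X'$ dominates a member of the list. Conversely, suppose that a good resolution graph of $X'$ is a subgraph of a graph $\Delta'$ with the same topological type as some $\Delta$. Removing a convex neighborhood of the subgraph from the plumbing of $\Delta'$ gives a strong cobordism from the link of $X'$ to the link of $\Delta$. Removing a convex neighborhood of $\Delta$ from its filling gives a strong cobordism from that link to $Y$. We compose the two.

It remains to show that the list is finite. Let $\Delta_0$ be the graph of the minimal resolution for $\Delta\subset W$, so that $L(\Delta)=L(\Delta_0)\oplus\langle-1\rangle^j$. By Lemma~\ref{lem:lattice}(2), the weights of $\Delta_0$ are at least $-m$, so we only need to bound the number of its vertices.

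Write $W$ as a blowup of a minimal filling $W_0$, with exceptional classes $\varepsilon_1,\dots,\varepsilon_n$. By \cite{Mc} and Gromov compactness, each $\varepsilon_i$ is represented by a connected union of closed $J$-holomorphic curves, with multiplicities. This union is either contained in $\Delta$ or disjoint from it. In the first case $\varepsilon_i\in\langle-1\rangle^j$, since $L(\Delta_0)$ has no vectors of square $-1$. In both cases $\varepsilon_i$ is orthogonal to $L(\Delta_0)$. So $\Delta_0$ has at most $b_2(W_0)$ vertices.

Li and Mak \cite{LM} proved that $2e+3\sigma$ is bounded below over all minimal strong fillings of a given contact 3-manifold, where $e$ is the Euler characteristic and $\sigma$ is the signature. By Lemma~\ref{lem:filling}, $2e(W_0)+3\sigma(W_0)=2-b_2(W_0)$. Hence $b_2(W_0)$ is bounded.
\end{proof}

We end with two examples. The first shows that the multiplicity bound in Theorem~\ref{thm:main} fails for non-rational $X$.

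\begin{example}\label{ex:nonrational}
For $k\geq 2$, the link $L(k,1)$ has a planar open book with $k$ boundary components, whose monodromy is the product $t_1\cdots t_k$ of the boundary twists. Attach $k-1$ one-handles to get a page of genus $h=k-1$ with connected boundary. The twists $t_i$ are now along disjoint nonseparating curves. The boundary twist $t_\partial$ is central, and by the chain relation it is a product of positive twists along nonseparating curves. Hence each $t_i^{-1}t_\partial$ is also such a product. This gives a Stein cobordism from $L(k,1)$ to the open book with monodromy $t_\partial^k$, which is the Milnor open book of the function $z$ on
$$
x^2+y^{2h+1}+z^{k(4h+2)}=0 .
$$
So there are Stein cobordisms from links of arbitrarily large multiplicity to links of double points.
\end{example}

\begin{example}\label{ex:hierarchy}
Let $\Gamma_k$ consist of $k$ copies of $E_7$, each joined at the end of its long arm to a central vertex of weight $-3k$. Laufer's algorithm shows that $\Gamma_k$ is rational, of multiplicity $3k$. Since $E_7$ does not embed in a diagonal lattice, the link has no planar multilink open book \cite{BP}.

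Suppose that $\Gamma_k$ is a subgraph of a rational graph $\Delta$, and write $L(\Delta)=L(\Delta_0)\oplus\langle-1\rangle^j$ as above. Every vector of square $-2$ lies in one of the two summands, so each copy of $E_7$ lies in $L(\Delta_0)$. It follows that $\Delta_0$ contains a graph of the same shape as $\Gamma_k$, with some central weight $-b$. Negative definiteness forces $b>3k/2$, and so $m(\Delta)>3k/2$. By Theorem~\ref{thm:strong}, the link of $\Gamma_k$ admits no strong cobordism to the link of a rational singularity of multiplicity at most $3k/2$. Thus the hierarchy of that theorem has infinitely many distinct levels.
\end{example}

\end{document}
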